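# Adjoint L-values and formal degrees from wildly ramified automorphic sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider cusp forms on a split adjoint group over a function field, with supercuspidal level structure of arbitrary depth. We show that the forms with a given Zariski dense parameter have an orthogonal basis of Frobenius traces of Hecke eigensheaves, each of squared norm $L(1,\mathrm{Ad})$. We deduce that the local parameters are inertially discrete and have exactly the adjoint conductor predicted by the formal degree conjecture. There is no restriction on the characteristic.

## Introduction

### 0.1. Overview

**0.1.1.** The paper [AGKRRV] recovers unramified automorphic functions as the trace of Frobenius on a category of sheaves. Together with the geometric Langlands equivalence ([GR], [OAI]), this describes them in terms of Langlands parameters. Level structure is left open in [AGKRRV, Sect. 3.4], and small characteristics are excluded from these results.

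**0.1.2.** Wild level structure brings a difficulty that is invisible in the unramified theory. The space of parameters should have twice the dimension of the moduli of bundles. Without ramification, this follows from Riemann–Roch. With ramification, one dimension involves a Swan conductor and the other involves the size of a subgroup of the loop group. Their equality is essentially the formal degree conjecture of Hiraga, Ichino and Ikeda [HII].

In this paper we relate automorphic functions to eigensheaves at a class of wild levels, and we obtain the equality of dimensions from this relation.

### 0.2. Formulation of the main results

**0.2.1. Minimal data.** Let $G$ be a split adjoint simple group over $\mathbb F_q$, of characteristic $p$. Put $k=\overline{\mathbb F}_q$ and $O=k[\![t]\!]$. Let $G_\nu\subset G(O)$ be the congruence subgroups.

Fix a subgroup $G_{\nu_0}\subset J\subset G(O)$ with $J/G_{\nu_0}$ connected and unipotent, and a multiplicative rank one local system $\chi$ on $J/G_{\nu_0}$. Both are assumed defined over $\mathbb F_q$. An element $g\in G(k(\!(t)\!))$ *intertwines* $\chi$ if $\chi\simeq\chi^g$ on the neutral component of $J\cap J^g$.

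We call $(J,\chi)$ *minimal* if every intertwining element normalizes $(J,\chi)$, and the group $\widetilde J$ of these elements has finite quotient $A=\widetilde J/J$. We assume this throughout, and set
$$c=\dim G(O)/J.$$

For $m\ge1$ write $Q=q^m$. Let $\Pi_m$ be the set of irreducible summands of the representation of $G(\mathbb F_Q(\!(t)\!))$ compactly induced from $(J(\mathbb F_Q),\chi)$. They are the supercuspidal representations $\pi=\text{c-Ind}_{\widetilde J(\mathbb F_Q)}\rho$, where $\rho$ is irreducible and contains $\chi$.

**0.2.2. The global setting.** Let $X/\mathbb F_q$ be a smooth projective geometrically connected curve of genus $g$. Let $S$ be a set of $s\geq1$ rational points with chosen uniformizers, and put $U=X-S$. Let $Y$ be the stack of $G$-bundles trivialized along $\nu S$, for $\nu\gg0$. It is acted on by $\mathbf J=(J/G_\nu)^S$, and
$$\mathsf d:=\dim Y/\mathbf J=(g-1)\dim G+sc.$$
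Let $\mathcal D$ be the category of $(\mathbf J,\chi)$-equivariant complexes on $Y$. Let $\mathcal A_m$ be the corresponding space of functions on $Y(\mathbb F_Q)$, with the counting inner product.

A parameter $\sigma:\pi_1(U)\to\check G$ is *dense* if its geometric monodromy is Zariski dense. Let $\mathcal A_m(\sigma)$ be the part of $\mathcal A_m$ whose parameters agree with $\sigma$ in $\check G_{\rm ad}$. A *$\sigma$-eigensheaf* is an irreducible perverse sheaf $\mathcal F\in\mathcal D$, defined over some finite field, such that
$$\mathsf H_W\mathcal F\simeq\mathcal F\boxtimes W_\sigma\qquad\text{for all }W\in\operatorname{Rep}(\check G_{\rm ad}).$$

**Main Theorem 0.2.3.** *Let $g\ge2$, and let $\sigma$ be a dense parameter occurring in $\mathcal A_1$.*

(a) *Up to isomorphism, there are finitely many $\sigma$-eigensheaves $\mathcal F_1,\dots,\mathcal F_r$, and $r\geq 1$.*

(b) *We have $\operatorname{Ext}^1(\mathcal F_i,\mathcal F_i)\simeq H^1(U,\check{\mathfrak g}_\sigma)$, and this space has dimension $2\mathsf d$.*

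(c) *Give the $\mathcal F_i$ Weil structures of weight $0$. For $m$ sufficiently large and divisible, their trace functions $f_i$ form an orthogonal basis of $\mathcal A_m(\sigma)$, and*
$$\|f_i\|^2=\det\big(1-Q^{-1}\mathrm{Frob}^m,\,H^1(U,\check{\mathfrak g}_\sigma)\big)=L(1,\mathrm{Ad}\,\sigma).$$

**0.2.4. The local statement.** Let $\varphi_\pi$ be the Genestier–Lafforgue parameter of $\pi$, and let $I$ be the inertia group. As in [HII], give $G(\mathbb F_q[\![t]\!])$ volume $|G(\mathbb F_q)|q^{-\dim G}$, and take an additive character $\psi$ of conductor $0$.

**Main Theorem 0.2.5.** *For every $\pi=\text{c-Ind}\,\rho$ in $\Pi_1$, we have $\check{\mathfrak g}^{\varphi_\pi(I)}=0$, and the Artin conductor of $\mathrm{Ad}\circ\varphi_\pi$ equals $2c$. Consequently, the formal degree of $\pi$ equals*
$$\frac{\dim\rho}{|A(\mathbb F_q)|}\cdot|\gamma(0,\mathrm{Ad}\circ\varphi_\pi,\psi)|.$$

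The last assertion follows from the first two, because $J(\mathbb F_q)$ has volume $q^{-c}$.

*Example 0.2.6.* The stable functionals of Reeder and Yu [RY] give minimal data with $J=G_{x,0+}$. Here the theorem says that the adjoint Swan conductor is the dimension of the reductive quotient at $x$, as predicted in [RY, Sect. 7.1]. In general the depth of $\chi$ is unbounded, and $\chi$ need not come from a tame torus.

*Remark 0.2.7.* The conjecture of [HII] is the above formula with $(A(\mathbb F_q),\rho)$ replaced by the centralizer of $\varphi_\pi$ and one of its representations. We do not compare these two finite groups, and we treat only representations that come from minimal data. We also do not determine the number $r$ in Theorem 0.2.3.

### 0.3. Outline of the proof

**0.3.1.** We construct a pure kernel on $Y\times Y$ whose trace function is an explicit multiple of the projector onto $\mathcal A_m(\sigma)$. The multiple is a coefficient of a complete Rankin–Selberg $L$-function. The main issue is to show that Hecke modifications running into $S$ produce the correct Euler factors.

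**0.3.2.** We then show that this kernel is a sum of exterior products. For this we regard level structure as a singularity of the curve, and smooth the singular curve in characteristic $0$.

**0.3.3.** The Gram matrix of the $f_i$ is now a matrix of virtual Frobenius modules. Hard Lefschetz shows that its weights span an interval of length $2\mathsf d$. Deformation theory shows that the length is $\dim H^1(X,j_*\check{\mathfrak g}_\sigma)$. Comparing the two gives the conductor.

### 0.4. Relation to earlier work

**0.4.1.** For $GL_n$, the conductor formula is due to [BHK], and a geometric computation of unramified Petersson norms is in [Ly]. Simple supercuspidals were introduced in [GrRe]. Their Kloosterman sheaves were studied in [HNY], where the conductor is found under restrictions on $p$. For tame supercuspidals, see [Sch] for formal degrees and [CF] for the identification of parameters. For classical groups over local function fields, see [AK].

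**0.4.2.** Several ideas used below are borrowed.

- Averaging functors come from [FGV2].
- The purity of Hecke kernels at supercuspidal level is due to Sawin and Templier [ST]. We extend it to modifications that meet $S$.
- Specializing automorphic sheaves from characteristic $0$ is the method of [GR].
- Commutator relations for the determinant line bundle, and their link to the adjoint $L$-function, appear in the unramified setting in [LW] and [W].

### 0.5. Organization of the paper

Sect. 1 sets up the automorphic category. Sect. 2 constructs the pure kernels. Sect. 3 collects facts about $\mathcal A_m$ for large $m$, which Sect. 4 uses to compute the Euler factors at $S$. Sect. 5 contains the degeneration argument. Sects. 6 and 7 treat eigensheaves and their norms. Sect. 8 completes the proofs of both theorems.

### 0.6. Notations and conventions

We fix $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Cohomology and $\operatorname{Ext}$ groups are geometric. A *constituent* of a complex is an irreducible subquotient of its perverse cohomology. We fix a Borel subgroup $B=TN$, write $N'=[N,N]$, and denote the unipotent radical of a parabolic $P$ by $N_P$. Asymptotic notation refers to $m\to\infty$, with all other data fixed.

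## 1. The automorphic category

In this section we record what minimality implies, and give a criterion for direct images to lie in a given subcategory.

### 1.1. Consequences of minimality

**1.1.1.** By Lang's theorem, a multiplicative local system on a connected group is determined by its trace function. So the Hecke algebra $\mathcal H_m$ of $(J(\mathbb F_Q),\chi)$ is a twisted group algebra of $A(\mathbb F_Q)$. This gives the description of $\Pi_m$ in Sect. 0.2.1.

**Lemma 1.1.2.**

(a) *For every proper parabolic $P$ over $k(\!(t)\!)$, the sheaf $\chi$ is non-trivial on the neutral component of $N_P\cap J$.*

(b) *Only finitely many double cosets in $N(k(\!(t)\!))\backslash G(k(\!(t)\!))/J$ carry a non-zero sheaf equivariant for a given Whittaker character and for $\chi$.*

(c) *There exists $g_0\in G(\mathbb F_q(\!(t)\!))$ with $g_0^{-1}G(k)g_0\cap\widetilde J=\{1\}$.*

*Proof.* A multiplicative local system that is trivial on the neutral component has trivial trace function for divisible $m$. By Mackey theory, (a) now follows from supercuspidality. Likewise (b) follows from uniqueness of Whittaker models, since the induced representation has length at most $|A|$.

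For (c), choose $u\in G(\mathbb F_q[\![t]\!])$ defining a Zariski dense arc in $G/B$. By noetherianity, its $M$-jet has trivial stabilizer in $G(k)$ for some $M$. Since $\widetilde J$ is bounded, a suitable coweight $\lambda$ satisfies $t^\lambda\widetilde Jt^{-\lambda}\cap G(O)\subset B(O)G_M$. Take $g_0=ut^\lambda$. ∎

### 1.2. Sheaves and functions

**1.2.1.** Since $\mathbf J$ is unipotent, $\mathcal D$ is a full subcategory of $D(Y)$. Let $\mathsf e$ be the $!$-averaging projector onto it.

A very unstable bundle has a parabolic reduction whose unipotent automorphisms surject onto $N_P(O/t^{\nu_0})^S$. By Lemma 1.1.2(a), the objects of $\mathcal D$ are therefore clean extensions from an open subset $Y_0$. It is the preimage of a quasi-compact open in $\mathrm{Bun}_G$ that does not depend on $\nu$. We take $\nu$ so large that $Y_0$ is a smooth separated algebraic space.

**1.2.2.** A *kernel* is a $(\chi,\chi^{-1})$-equivariant complex on $Y\times Y$. Kernels act by $!$-convolution $\star$. We normalize it so that the unit $\Delta$ is perverse and pure of weight $0$. A Weil kernel $\mathcal K$ defines an operator $[\mathcal K]$ on $\mathcal A_m$, whose matrix is $\pm Q^{\mathsf d/2}\operatorname{tr}\mathcal K$. In particular, $\dim\mathcal A_m=O(Q^{\mathsf d})$.

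An element $a\in A$ at a point of $S$ defines a t-exact translation functor $\delta_a$.

**1.2.3.** A pure complex $\mathcal K$ of weight $0$ is *symmetric about $n$* if ${}^pH^{n-i}\mathcal K\simeq{}^pH^{n+i}\mathcal K(i)$ for all $i$. For such $\mathcal K$, consider
$$\limsup_m\ Q^{-n}\sum|\operatorname{tr}\mathcal K|^2,$$
the sum being over $\mathbb F_Q$-points. By [Ka, Ch. 1], this is infinite unless $\mathcal K[n]$ is perverse. In the perverse case it is the sum of the squares of the multiplicities of the geometric constituents. If that sum is $1$, the upper limit is a limit.

**1.2.4.** The space $\mathcal A_m$ consists of cusp forms. By [VLaf] and [GL], it decomposes according to semisimple parameters $\tau:\pi_1(U_{\mathbb F_Q})\to\check G$. The decomposition is compatible with Satake parameters on $U$. If $\pi$ occurs at $x\in S$ in the $\tau$-summand, then $\varphi_\pi$ is the semisimplification of $\tau$ at $x$.

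By [LLaf], every irreducible summand of $W_\tau$ is pure of some real weight. We call $\tau$ *pure* if all these weights vanish, for all $W$. Dense parameters are pure.

### 1.3. Integration and regluing

**1.3.1.** Let $\mathcal K$ be a kernel, and let $\Sigma$ be a finite set of irreducible perverse objects of $\mathcal D$. Denote by $\mathcal C=\mathcal C(\mathcal K,\Sigma)$ the class of bounded above complexes $\mathcal G$ on $Y$ such that all constituents of $\mathcal K\star\mathcal G$ lie in $\Sigma$. It is closed under cones and summands, and contains $\ker\mathsf e$.

**Lemma 1.3.2.** *Let $Z$ be a stack of finite type and $\mathcal G$ a complex on $Y\times Z$. If its fibers over $Z(k)$ lie in $\mathcal C$, then so does its $!$-pushforward to $Y$.*

*Proof.* Using a smooth hypercover, we may assume that $Z$ is a scheme. By noetherian induction we may shrink $Z$. So assume that $Z$ is smooth and that the constituents $M$ of $\mathcal K\star\mathcal G$ are ULA over $Z$. Assume also that the spaces $\operatorname{Hom}(\mathcal F,M_z)$, for $\mathcal F\in\Sigma$, form local systems.

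Restriction to a fiber is then exact up to a shift, so the constituents of $M_z$ lie in $\Sigma$. We obtain a non-zero map $\mathcal F\boxtimes\mathcal L\to M$ for some $\mathcal F\in\Sigma$. Hence $M$ is an exterior product with first factor $\mathcal F$. ∎

**1.3.3.** Let $R$ be either $N_P$ for a proper parabolic $P$, or $N'$, in which case $P=B$. Let $\mathbb A$ be the adeles of $k(X)$. For $g\in G(\mathbb A)$, let $R_g$ be the intersection of $R(\mathbb A)$ with the $g$-conjugate of the level subgroup. The *orbit sheaf* $\mathcal O^R_g$ is the $!$-image in $Y$ of the constant sheaf on $R(k(X))\backslash R(\mathbb A)/R_g$.

Let $f:Z\to Y$ be a morphism of finite type, and suppose that the bundles parametrized by $Z$ carry a generic $P$-reduction. For $y\in U$, let $Z_y$ be the open locus where the given data are regular at $y$. Suppose that these loci cover $Z$, and that regluing the bundle by loops in $R$ at $y$ lifts to $Z_y$.

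Bounding the poles of the loops gives groupoids $\mathrm{pr},\mathrm{act}:\mathcal R_j\rightrightarrows Z_y$, with both maps affine space fibrations. A complex $\mathcal W$ on $Z$ is *$R$-invariant* if $\mathrm{pr}^*\mathcal W\simeq\mathrm{act}^*\mathcal W$ for all $y$ and $j$. Since the groupoids are smooth, invariance is preserved by $!$-extension, intermediate extension and nearby cycles.

**Lemma 1.3.4.**

(a) *If all the $\mathcal O^R_g$ lie in $\mathcal C$, then $f_!\mathcal W\in\mathcal C$ for every $R$-invariant $\mathcal W$.*

(b) *If $\mathcal W$ is $N_P$-invariant, then $\mathsf e f_!\mathcal W=0$.*

*Proof.* For (a), stratify so that $Z=Z_y$. Up to a shift, $f_!\mathcal W\simeq(f\circ\mathrm{act})_!\mathrm{pr}^*\mathcal W$. The orbits meeting $f^{-1}(Y_0)$ form a bounded family. By Riemann–Roch, for $j\gg0$ each relevant fiber of $\mathrm{pr}$ is an affine space fibration over the corresponding adelic quotient. So $f_!\mathcal W$ is an integral of orbit sheaves, and Lemma 1.3.2 applies.

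For (b), note that $\mathcal O^{N_P}_g$ is equivariant, with trivial character, for the neutral component of $g_x^{-1}N_Pg_x\cap J$. By Lemma 1.1.2(a), it is killed by $\mathsf e$. Now apply (a) to $\mathcal C(\Delta,\emptyset)$. ∎

## 2. Averaging kernels

In this section we extend the averaging functors across $S$ so that they become pure.

### 2.1. Statement of the result

**2.1.1.** Let $V\in\operatorname{Rep}(\check G)$. Let $E$ be a sheaf on $U$ that is the middle extension of a local system, pure of weight $0$. We normalize the Hecke functor $\mathsf H_V$ with no shift along $U$. Put
$$\mathrm{Av}\,\mathcal G=R\Gamma_c(U,\mathsf H_V\mathcal G\otimes E),$$
and let $\mathrm{Av}^n$ be the $S_n$-invariants in the $n$-th iterate. The series $\sum t^n[\mathrm{Av}^n\Delta]$ acts on the $\tau$-summand of $\mathcal A_m$ by $L(U,V_\tau\otimes E,t)$.

**Theorem 2.1.2.** *There exist kernels $\mathcal N_n=\mathcal N_n(V,E)$ with the following properties.*

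(a) *$\mathcal N_n$ is pure of weight $0$ and symmetric about $n$.*

(b) *It has a finite filtration, starting with $\mathrm{Av}^n\Delta$, with graded pieces*
$$\Big(\mathop{\star}_{x\in S}b_{x,j_x}\Big)\star\mathrm{Av}^{n-\sum j_x}\Delta,\qquad j_x\ge0,\quad \textstyle\sum j_x\le n.$$
*Here $b_{x,0}=\delta_1$. For $j>0$, we have $b_{x,j}=\bigoplus_a\delta_a\otimes b^a_{x,j}$, where the complexes $b^a_{x,j}$ have degrees and weights $\le j-1$. They depend only on $V$, $j$ and the local monodromy of $E$ at $x$.*

*Moreover, $\mathsf H_V\Delta[1]$ is perverse on $Y\times Y\times U$.*

Write $\mathfrak b_x(t)=\sum_j[b_{x,j}]t^j\in\mathcal H_m[\![t]\!]$. On the $\tau$-summand we obtain
$$\sum_n t^n[\mathcal N_n]=L(U,V_\tau\otimes E,t)\prod_{x\in S}\mathfrak b_x(t).\tag{2.1}$$
For $j>0$, the operator norm of $[b_{x,j}]$ is $O(Q^{(j-1)/2})$.

### 2.2. Proof of Theorem 2.1.2

**2.2.1. Step 1: a compactification.** Choose a representation $V_0$ of $G$ such that the closure of $G$ in $\mathbb P(\operatorname{End}V_0)$ is the wonderful compactification $\overline G$; see [BK, Sect. 6.1].

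Let $\mathrm{Hk}$ classify a divisor $D\in X^{(n)}$, two points $\mathcal E_1,\mathcal E_2\in Y$, and an isomorphism of bundles $\gamma$ away from $D$. We require that $V_0(\gamma)$ have poles bounded by $aD$, where $a$ is large in terms of $V$.

Over $U^{(n)}$, consider the closed locus where $\gamma$ lies in $J$ at every point of $S$. On it, take the tensor product of $\chi$ with the symmetrization of the Satake sheaf of $V^{\boxtimes n}$ twisted by $E^{\boxtimes n}$. Call this $\mathcal S$. Its $!$-image in $Y\times Y$ is $\mathrm{Av}^n\Delta$, and $\mathcal S[n]$ is perverse and pure.

Let $\overline{\mathrm{Hk}}$ classify instead non-zero pairs $(h,z)$ up to scaling. Here $z$ is a scalar, $h:(V_0)_{\mathcal E_1}\to(V_0)_{\mathcal E_2}(aD)$, and away from $D$ the pair lies in the closure of $\{(zg,z):g\in G\}$. This stack is projective over $Y\times Y\times X^{(n)}$. The locus $z\ne0$ is $\mathrm{Hk}$, which is therefore affine over the same base.

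Let $\mathcal N_n$ be the image in $Y\times Y$ of the intermediate extension $\overline{\mathcal S}$. Point (a) follows from relative hard Lefschetz [BBD].

**2.2.2. Step 2: the boundary.** We claim that the locus $z=0$ contributes nothing, for each value of $D$.

Let $\overline T\simeq\mathbb A^{\operatorname{rk}G}\subset\overline G$ be the chart whose coordinates are the simple roots. The map $G\times G\times\overline T\to\overline G$ is smooth and surjective. Suppose that $y\in U-D$ and $h(y)\neq0$. Passing to a smooth cover, we may trivialize both bundles on the formal disc at $y$ so that $h$ becomes an arc $\vartheta$ in $\overline T$.

For $u\in N$, the element $\vartheta u\vartheta^{-1}$ is regular in $\vartheta\in\overline T$, and $hu=(\vartheta u\vartheta^{-1})h$. So a loop $u$ in $N$ acts by regluing $\mathcal E_1$ by $u$ and $\mathcal E_2$ by $\vartheta u\vartheta^{-1}$. This action preserves $\mathcal S$, and hence $\overline{\mathcal S}$.

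If $z=0$, then $\det h=0$. So $h$ lies generically in the orbit attached to a proper parabolic $P$. For $y$ in the locus where it does so, and $u\in N_P$, we have $\vartheta u\vartheta^{-1}=1$. Thus, with $\mathcal E_2$ and $D$ fixed, $\overline{\mathcal S}$ is $N_P$-invariant on this stratum. Its direct image lies in $\mathcal D$, so it vanishes by Lemma 1.3.4(b).

In particular, $\mathsf H_V\Delta$ is symmetric about $1$. It lies in perverse degrees $\geq1$ by Artin vanishing. This proves the last assertion of the theorem.

**2.2.3. Step 3: factorization.** Stratify $\mathrm{Hk}$ by writing $D=D'+\sum j_xx$ with $D'\subset U$. Near such a stratum, $\mathrm{Hk}$ and $\mathcal S$ are smooth-locally products of their local models at $D'$ and at the points $x$. Intermediate extension commutes with exterior products.

The factor at $x$ restricts to a bi-equivariant complex $b_{x,j_x}$ on the loop group. By minimality, it is supported on $\widetilde J$. The bound on its degrees is the support condition for an intermediate extension. The bound on its weights then follows from purity. This gives (b). ∎

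## 3. The spectrum over large fields

We show here that, for large $m$, all parameters are pure and most are dense.

### 3.1. Two uniform bounds

**Lemma 3.1.1.** *For fixed $W\in\operatorname{Rep}(\check G)$, the Swan conductor of $W\circ\varphi_\pi$ is bounded independently of $m$ and $\pi\in\Pi_m$.*

*Proof.* Consider the automorphisms $\theta:t\mapsto t(1+at^l)$, with $a\in\mathbb F_Q$. For $l\ge l_0$, with $l_0$ independent of $m$, they act trivially on $\widetilde J/G_{\nu_0}$. So they fix $\pi$. The parametrization of [GL] is canonical, so they also fix $\varphi_\pi$.

Put $w=\dim W$. Let $\pi'$ be the representation of $GL_w$ attached to $W\circ\varphi_\pi$ by [LRS]. It is $\theta$-invariant, and its depth $\delta$ is the largest slope of $W\circ\varphi_\pi$. Suppose that $\delta>0$ and $Q>w$.

By [MP], $\pi'$ contains a character of a Moy–Prasad subgroup of level $(\delta/2)+$, given by a form $\beta\,dt/t$. The matrix $\beta$ has valuation $-\delta$, is well defined up to valuation $-\delta/2$, and has non-nilpotent leading term. Some coefficient $\beta_i$ of its characteristic polynomial therefore has valuation exactly $-i\delta$.

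This character intertwines with its $\theta$-conjugate. Hence the $i$-differential $\omega=\beta_i(dt/t)^i$ satisfies
$$\operatorname{val}(\theta^*\omega/\omega-1)\ge\delta/2.$$

Let $v$ be the order of $\omega$. Expand $\theta^*\omega/\omega=\sum_j a^jt^{jl}(c_j+O(t))$. Then
$$\sum c_ju^j=(1+u)^v(1+(l+1)u)^i.$$
The series for $l\equiv0$ and for $l\equiv-1 \pmod p$ have ratio $(1+u)^i$. So for some $l\le l_0+p$, there is $1\le j\le i$ with $c_j\ne0$. The coefficient of $t^{jl}$ is then a polynomial in $a$ of degree $j<Q$. It is non-zero for some $a$, whence $\delta\le2w(l_0+p)$. ∎

**Lemma 3.1.2.** *Fix $W$ and $\epsilon>0$. For $m\gg0$ and all $\tau$ in $\mathcal A_m$, the weights of $W_\tau$ are less than $\epsilon$ in absolute value.*

*Proof.* By the last assertion of Theorem 2.1.2, for fixed $W'$ the traces of $W'_\tau$ at points of $U(\mathbb F_Q)$ are $O(Q^{(\mathsf d+1)/2})$. Apply this to all exterior powers of $W^{\otimes l}$ and of its dual, with $l$ large. ∎

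### 3.2. Generic bundles

**Lemma 3.2.1.** *Given $l$, let $s$ be large in terms of $G$ and $l$. Then there is a non-empty geometrically irreducible $\mathbf J$-stable open $Y^\circ\subset Y_0$ whose points have no rational automorphism $\gamma\ne1$ of either of the following kinds:*

(i) *$\gamma$ lies in $J$ at $S$, and has a polar divisor of degree $\le l$ on $U$;*

(ii) *$\gamma$ lies in $\widetilde J$ at $S$, and is regular on $U$.*

*Proof.* Work in the neighborhood of the trivial bundle where $\operatorname{End}(V_0)_{\mathcal E}$ is semistable. For fixed $\mathcal E$, the $\gamma$ with at most $l$ poles form a family whose dimension is bounded in terms of $G$ and $l$. Each $\gamma\neq1$ equals $1$ at no more than $l$ points. At every other point of $S$, lying in $J$ is a proper closed condition on the level structure. A dimension count gives (i).

Suppose that a generic point has an automorphism $\gamma$ of kind (ii), with class $a\in A^S$. Make a generic Hecke modification at $y\in U$, of a fixed regular type in the coroot lattice. The result is again generic, so it has an automorphism $\gamma'$ of class $a$. By (i), with $l$ enlarged if necessary, $\gamma'=\gamma$. Hence $\gamma(y)$ fixes a generic flag. So $\gamma(y)=1$ for generic $y$, and $\gamma=1$. ∎

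**Proposition 3.2.2.** *Let $s$ be large in terms of $G$, and let $m\gg0$. For $\mathcal E\in Y^\circ(\mathbb F_Q)$, let $v\in\mathcal A_m$ be the projection of the delta function at $\mathcal E$.*

(a) *The vector $v/\|v\|$ generates the regular representation of $\mathcal H_m^{\otimes S}$ isometrically. In particular, each tuple in $\Pi_m^S$ carries a proportion at least $|A|^{-s}$ of $\|v\|^2$.*

(b) *The non-dense parameters carry a proportion $o(1)$ of $\|v\|^2$. So do, uniformly in a dense $\sigma$ occurring in $\mathcal A_m$, those $\tau$ with $\check{\mathfrak g}_\tau\simeq\check{\mathfrak g}_\sigma$ geometrically.*

*Proof.* Point (a) is Lemma 3.2.1(ii).

The group $\check G$ has finitely many conjugacy classes of maximal proper reductive subgroups. So there is a finite set of non-trivial irreducible $W$ such that, for any non-dense $\tau$, one of the $W_\tau$ has geometric invariants.

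For $j\le\dim W$, let $T_j$ be the Hecke operator whose eigenvalue is $\sum_{y\in U(\mathbb F_{Q^j})}\operatorname{tr}(W_\tau,y)$. By Lemma 3.2.1(i), $\|T_jv\|^2/\|v\|^2$ is computed by the product of the spherical Plancherel measures. The Plancherel mean of $\operatorname{tr}W$ at a place of norm $Q^j$ is $O(Q^{-j})$, and only $O(Q^{j/2})$ points have smaller degree. Hence $\|T_jv\|^2=O(Q^j)\|v\|^2$.

Suppose that $W_\tau$ has geometric invariants. By Lemma 3.1.2, the eigenvalues on $H^2_c$ have size at least $Q^{1-\epsilon}$. Those on $H^1_c$ have size at most $Q^{1/2+\epsilon}$, and their number is bounded by Lemma 3.1.1. By Newton's identities, some $T_j$ has eigenvalue $\gg Q^{j(1-\epsilon)}$ on $\tau$. Chebyshev's inequality gives the first claim.

The second claim follows in the same way from $\check{\mathfrak g}_\tau\otimes\check{\mathfrak g}_\sigma$. ∎

**Corollary 3.2.3.** *For any $(X,S)$ and $m\gg0$, all parameters in $\mathcal A_m$ are pure.*

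*Proof.* By the proposition, applied to an auxiliary curve, every $\pi\in\Pi_m$ occurs with a dense parameter. So the weights of $W\circ\varphi_\pi$ are integers, by [De, 1.8.4]. By the same result, the summands of any $W_\tau$ have integral weights. Now use Lemma 3.1.2. ∎

## 4. The Euler factor at a ramified point

### 4.1. Statement of the result

Keep $V$ and $E$ as in Sect. 2. For a pure $\tau$ with component $\pi$ at $x$, put
$$\beta_\pi(t)=\det\big(1-t\,\mathrm{Frob},(V_\tau\otimes E)^{I_x}\big).$$
This depends only on $\pi$, $V$ and the local monodromy of $E$. Indeed, by [De, 1.8.4], the monodromy operator of a pure sheaf is determined by the semisimplification.

**Theorem 4.1.1.** *For $m\gg0$, the series $\mathfrak b_x(t)$ acts on each $\pi\in\Pi_m$ by $\beta_\pi(t)^{-1}$. Thus (2.1) is the complete $L$-function $L(X,j_*(V_\tau\otimes E),t)$.*

### 4.2. Proof of Theorem 4.1.1

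**4.2.1. Step 0.** Let $P_\pi(t)$ be the matrix power series by which $\beta_\pi\mathfrak b_x$ acts on the $(J,\chi)$-eigenspace of $\pi$. We must show that $P_\pi=1$. For $j>0$, its $j$-th coefficient is $O(Q^{(j-1)/2})$.

The assertion is local. Pulling back to a cover split over $x$, we may assume that $s$ is as large as we wish, and that $E$ has the same local monodromy at all points of $S$.

Fix a closed point $y\in U$ where $E$ is lisse. For $l$ large and prime to $p$, choose $f_0\in H^0(\mathcal O(ly-S))$ with a pole of order exactly $l$. Put
$$E_f=E\otimes\mathcal L_\psi(f),\qquad f\in f_0+H^0(\mathcal O((l-1)y-S)),$$
where $\mathcal L_\psi$ is an Artin–Schreier sheaf. Twisting does not change $\mathfrak b_x$.

For pure $\tau$, the complete $L$-function $L_f(\tau,t)$ of $V_\tau\otimes E_f$ is a polynomial with zeros on $|t|=Q^{-1/2}$. For fixed $l$, its degree depends only on the tuple $\underline\pi$ of local components. Formula (2.1) becomes
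$$\sum t^n[\mathcal N_n(V,E_f)]=L_f(\tau,t)\,P_{\underline\pi}(t),\qquad P_{\underline\pi}=\bigotimes_xP_{\pi_x}.\tag{4.1}$$

**4.2.2. Step 1.** We claim that $\mathcal N_n(V,E_f)=0$ for $n\gg0$, whatever the field of definition of $f$.

By Lemma 3.1.1, the polynomials $L(U,V_\tau\otimes E_f,t)$ have bounded degree. For $n$ beyond this bound, every term of $[\mathcal N_n]$ in (2.1) involves some $b_{x,j}$ with $j>0$. By Corollary 3.2.3, the operator norm of $[\mathcal N_n]$ is then $O(Q^{(n-1)/2})$. Hence $\sum|\operatorname{tr}\mathcal N_n|^2=O(Q^{n-1})$, and Sect. 1.2.3 gives the claim.

**4.2.3. Step 2.** We claim that $P_\pi$ is a polynomial.

Fix $m\gg0$. By Proposition 3.2.2, there is a pure $\tau$ with component $\pi$ at all points of $S$. By Step 1, $L_f(\tau,t)P_\pi^{\otimes s}$ is a polynomial for every $f$ over $\mathbb F_Q$.

Let $w$ be the rank of $V_\tau\otimes E$. Let $\Theta_f$ be the unitary matrix with characteristic polynomial $L_f(\tau,Q^{-1/2}t)$. Put $M=(l-1)\deg y-s-2g$, and let $l\to\infty$. The size of $\Theta_f$ is $wM+O(1)$.

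Let $j\le M$ and $z\in X(\mathbb F_{Q^j})$. The average of $\psi(\operatorname{Tr}f(z))$ over $f$ vanishes unless $z\in S\cup\{y\}$ or $p$ divides $j/\deg z$. By the trace formula, the average of $\operatorname{tr}\Theta_f^j$ is at most $w(1+O(Q^{-j/4}))$ in absolute value.

By positivity of the Fejér kernel, the multiplicity of an eigenvalue $u$ of $\Theta_f$ is at most
$$\frac1M\sum_{|j|<M}\Big(1-\frac{|j|}M\Big)u^{-j}\operatorname{tr}\Theta_f^j.$$
The average of this expression is at most $2w+o(1)$. So for any given point, some $L_f$ vanishes there to order at most $2w+1$.

It follows that, for every entry $\wp$ of $P_\pi$, the series $\wp^s$ is rational, with finite poles of order at most $2w+1$. The same holds for $s+1$, so $\wp$ is rational. Taking $s>2w+1$, we see that $\wp$ has no finite poles.

**4.2.4. Step 3.** Now fix $l$ and take $f=f_0$. Let $n$ be maximal such that $\mathcal N_n$ is non-zero on $Y\times Y^\circ$. Let $n_{\underline\pi}$ be the degree of $L_f$.

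Apply (4.1) to the vectors $v$ of Proposition 3.2.2. No non-zero element of $\mathcal H_m^{\otimes S}$ kills $v$. Therefore
$$n_{\underline\pi}+\deg P_{\underline\pi}\le n\qquad\text{for all }\underline\pi.\tag{4.2}$$

If $n_{\underline\pi}=n$, then $Q^{-n/2}[\mathcal N_n]$ is unitary on the $\underline\pi$-component. Otherwise, its norm there is $O(Q^{-1/2})$. Let $\mu_m\leq1$ be the proportion of $\|v\|^2$ carried by the tuples with $n_{\underline\pi}=n$. Summing over $Y^\circ(\mathbb F_Q)$, we find
$$Q^{-n}\sum_{Y\times Y^\circ}|\operatorname{tr}\mathcal N_n|^2=\mu_m+o(1).$$
By Sect. 1.2.3, this forces $\mu_m\to1$. Every tuple has mass at least $|A|^{-s}$, so $\mu_m=1$ for $m\gg0$. Now (4.2) gives $P_{\underline\pi}=1$. ∎

## 5. Generation by Poincaré sheaves

### 5.1. Statement of the result

**5.1.1.** Fix a non-degenerate character of $N(k(X))\backslash N(\mathbb A)$. For $g\in G(\mathbb A)$ such that it is trivial on $N_g$, let $\mathsf P_g$ be the $!$-image in $Y$ of the resulting rank one sheaf on $N(k(X))\backslash N(\mathbb A)/N_g$.

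**Theorem 5.1.2.** *If a class $\mathcal C=\mathcal C(\mathcal K,\Sigma)$ contains all the $\mathsf P_g$, then it contains the skyscraper sheaf $\delta_{\mathcal E}$ at every $\mathcal E\in Y(k)$.*

**5.1.3.** Our input is the following theorem of Færgeman and Raskin [FR, Theorem A]. *For a reductive group and a smooth projective curve in characteristic $0$, a cuspidal D-module on $\mathrm{Bun}_G$ with vanishing enhanced Whittaker coefficient is zero.* The enhanced coefficient records the Whittaker coefficients of all Hecke translates, in families.

### 5.2. Proof of Theorem 5.1.2

**5.2.1. Step 1.** By Fourier inversion on $N/N'$, the sheaf $\mathcal O_g^{N'}$ is an integral of twisted $N$-orbit sheaves, over a vector space of characters.

The sheaves with degenerate character are killed by $\mathsf e$, as in Lemma 1.3.4(b). Since $G$ is adjoint, $T(k(X))$ is transitive on the non-degenerate characters. So the remaining sheaves are of the form $\mathsf P_{g'}$.

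By Lemmas 1.3.2 and 1.3.4, $\mathcal C$ therefore contains $f_!\mathcal W$ whenever $\mathcal W$ is invariant under $N'$ or under some $N_P$.

**5.2.2. Step 2: a singular curve.** Take $g_0$ from Lemma 1.1.2(c). For $a\gg0$, put $O'=k[\![t^a,t^{a+1}]\!]$ and $H=g_0^{-1}G(O')g_0$. Then $H\cap\widetilde J$ is the pro-unipotent radical of $H$, and it is contained in $G_\nu$.

Let $X'$ be the curve with normalization $X$ whose completed local rings at $S$ are $O'$. Put $Y'=\mathrm{Bun}_G(X')$. Translation by $g_0$ identifies $Y'$ with the stack of bundles with level $H^S$.

A sufficiently deep full level gives a correspondence between $Y$ and $Y'$. Let $\Phi:D(Y)\to D(Y')$ and $\Phi':D(Y')\to D(Y)$ be the two pull-push functors. The functor $\mathsf e\Phi'\Phi\mathsf e$ is convolution with the two-sided $(J,\chi)$-average of the constant sheaf on $H$. Only $H\cap\widetilde J$ contributes, so this functor is a shift of $\mathsf e$.

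The complex $\Phi\mathsf e\delta_{\mathcal E}$ is an integral of skyscrapers on $Y'$. So it suffices to show that $\Phi'\delta_{\mathcal E'}\in\mathcal C$ for all $\mathcal E'\in Y'(k)$.

**5.2.3. Step 3: characteristic zero.** The singularities of $X'$ are planar. Hence $X'$ lifts to a flat projective curve $\mathcal X$ over $W(k)$ with smooth generic fiber. Choose a smooth affine chart $Z\to\mathrm{Bun}_G(\mathcal X)$ through $\mathcal E'$. Let $\Delta_Z$ be the $!$-image of the constant sheaf under its graph.

On the geometric generic fiber, consider
$$\mathrm{Bun}_G\xleftarrow{\ \mathsf p\ }\mathrm{Bun}_B\xrightarrow{\ \mathsf q\ }\mathrm{Bun}_{B/N'}.$$
The functor $\mathsf q_*\mathsf p^!$ is conservative on D-modules. Indeed, if it kills $\mathcal G$, then by base change the analogous functor for each Levi subgroup kills the constant term of $\mathcal G$. By induction, $\mathcal G$ is cuspidal. Its Whittaker coefficients factor through $\mathsf q_*\mathsf p^!$, so $\mathcal G=0$ by Sect. 5.1.3.

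Conservativity persists after tensoring with the category of D-modules on $Z$. By the Riemann–Hilbert correspondence and Artin's comparison theorem, it holds for ind-constructible $\ell$-adic sheaves on $Z\times\mathrm{Bun}_G$.

The object $\Delta_Z$ is compact. It is therefore a retract of a finite iterated cone of objects $(\mathrm{id}\times\mathsf p)_!(\mathrm{id}\times\mathsf q)^*\mathcal G$, with $\mathcal G$ compact.

**5.2.4. Step 4: specialization.** Let $\Psi$ be the functor of nearby cycles over the integral closure of $W(k)$ in an algebraic closure of its fraction field. It preserves constructibility, and commutes with proper direct image and smooth pullback (see [HS]).

Embed each component of $\mathrm{Bun}_B$ into the stack of rank one subsheaves of $(V_0)_{\mathcal E}$, of fixed degree, that lie generically in the highest weight cone. This stack is closed in a Quot scheme, so it is projective over $\mathrm{Bun}_G(\mathcal X)$. Regluing at smooth points of $\mathcal X$ acts on it. Thus $\Psi$ sends each generator from Step 3 to the direct image of an $N'$-invariant complex.

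The functor $\Phi'$ only changes the data at $S$, so it commutes with regluing. By Step 1, the fiber $(\Psi\Delta_Z)_{\mathcal E'}$ is carried by $\Phi'$ into $\mathcal C$.

Finally, compactify the diagonal of $\mathrm{Bun}_G(\mathcal X)$ as in Sect. 2.2.1, with $n=0$. The open part is smooth over $W(k)$. Hence there is a map
$$\delta_{\mathcal E'}\to(\Psi\Delta_Z)_{\mathcal E'}$$
whose cone comes from the boundary. By the argument of Sect. 2.2.2, nearby cycles are $N_P$-invariant on each boundary stratum. So $\mathsf e\Phi'$ kills the cone, and $\Phi'\delta_{\mathcal E'}\in\mathcal C$. ∎

## 6. Eigensheaves

In this section and the next, $X$ and $\sigma$ are as in Theorem 0.2.3. Here we prove point (a) of that theorem.

### 6.1. The projector

**6.1.1.** Choose a non-trivial irreducible $V\in\operatorname{Rep}(\check G_{\rm ad})$ whose highest weight is fixed by no non-trivial diagram automorphism. Then $V_\tau\simeq V_\sigma$ geometrically if and only if $\tau$ and $\sigma$ agree in $\check G_{\rm ad}$. Put $\mathcal N_n=\mathcal N_n(V,V_\sigma^\vee)$.

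Let $\alpha_1,\dots,\alpha_{2h}$ be the Frobenius eigenvalues, over $\mathbb F_Q$, on the symplectic space $H^1(X,j_*\operatorname{End}V_\sigma)$. On $\mathcal A_m(\sigma)$, the complete $L$-function is
$$\frac{\prod(1-\alpha_it)}{(1-t)(1-Qt)}.$$
On the other summands it is a polynomial of bounded degree. By Theorem 4.1.1, for $n\gg0$ and $m\gg0$ we have
$$[\mathcal N_n]=\lambda_n\cdot\mathrm{pr}_\sigma,\qquad\lambda_n=(Q^h+Q^{h+1}+\dots+Q^n)\prod_i(1-\alpha_i^{-1}),\tag{6.1}$$
where $\mathrm{pr}_\sigma$ is the orthogonal projector onto $\mathcal A_m(\sigma)$.

We note that $\mathcal N_n\ne0$. Indeed, for large $n$ the operator $[\mathrm{Av}^n\Delta]$ is non-zero for $m=1$, and hence for infinitely many $m$. It factors through $\mathrm{pr}_\sigma$, so $\mathcal A_m(\sigma)\neq0$ for those $m$.

**6.1.2.** The Hecke functors are t-exact on mixed sheaves, also in the presence of parameters. Indeed, they send a pure perverse sheaf to a symmetric pure complex. By Corollary 3.2.3 they are bounded on functions, so Sect. 1.2.3 applies.

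We will repeatedly use the following fact. Let $W\mapsto n_W$ be a map from irreducible representations of $\check G_{\rm ad}$ to a monoid, with $n_{\mathbf 1}=1$. Then
$$\big(n_{W''}=n_Wn_{W'}\text{ whenever }W''\subset W\otimes W'\big)\ \Longrightarrow\ n_W=1\text{ for all }W.\tag{6.2}$$
This holds because the universal grading group of $\operatorname{Rep}(\check G_{\rm ad})$ is dual to the center, which is trivial.

**Lemma 6.1.3.** *For mixed $\mathcal G$, all constituents of $\mathcal N_n\star\mathcal G$ are $\sigma$-eigensheaves. The trace function of a $\sigma$-eigensheaf lies in $\mathcal A_m(\sigma)$ for $m$ large and divisible.*

*Proof.* By (6.1), the pure complexes $\mathsf H_W\mathcal N_n$ and $\mathcal N_n\boxtimes W_\sigma$ have the same trace functions. So they are geometrically isomorphic.

Let $M_i$ be the constituents of $\mathcal N_n\star\mathcal G$. By exactness and purity, $\mathsf H_WM_i=\bigoplus_j(M_j\boxtimes W_\sigma)^{(n_W)_{ij}}$ for irreducible $W$. By fusion, the matrices $n_W$ satisfy the hypothesis of (6.2). This proves the first assertion.

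For the second, consider the operator $\sum_{y\in U(\mathbb F_Q)}\overline{\operatorname{tr}(V_\sigma,y)}\,[\mathsf H_{V,y}]$. On the trace function of an eigensheaf, its eigenvalue has absolute value $Q+O(Q^{1/2})$. On the complement of $\mathcal A_m(\sigma)$, its norm is $O(Q^{1/2})$. ∎

### 6.2. Finiteness

**Theorem 6.2.1.** *There are finitely many $\sigma$-eigensheaves $\mathcal F_1,\dots,\mathcal F_r$. Geometrically, for $n\gg0$,*
$$\mathcal N_n\simeq\bigoplus_{i,j}(\mathcal F_i\boxtimes\mathbb D\mathcal F_j)\otimes M^n_{ij}$$
*for some graded vector spaces $M^n_{ij}$.*

*Proof.* First, the number of parameters in $\mathcal A_m(\sigma)$ is bounded by a constant $C$. They are twists of $\sigma$ by characters with values in $Z(\check G)$. At each $x\in S$ there are at most $|A|$ local parameters, and each has boundedly many self-twists. There are also boundedly many everywhere unramified twists.

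Let $\mathcal F$ be an eigensheaf. Consider all its translates $\mathsf H_{W_1,y_1}\cdots\mathsf H_{W_l,y_l}\mathcal F$, with $W_i\in\operatorname{Rep}(\check G)$ and $y_i\in U(k)$. They are pure and perverse. For each large and divisible $m$, those defined over $\mathbb F_Q$ have trace functions in a space of dimension at most $C$.

These translates have finitely many constituents in total. Otherwise we could pick $C+1$ of them, each with a constituent not occurring in the preceding ones. Their trace functions would be linearly independent for suitable $m$.

By the Casselman–Shalika formula [FGV1] and Lemma 1.1.2(b), every non-zero $\mathsf e\mathsf P_g$ is, up to a shift, a Hecke translate of one of finitely many such objects. The kernel $\mathcal N_n$ commutes with each $\mathsf H_{W,y}$, since the two composites are pure with equal trace functions. Hence the constituents of all the $\mathcal N_n\star\mathsf P_g$ form a finite set $\Sigma$ of eigensheaves.

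By Theorem 5.1.2, all fibers of $\mathcal N_n$ over the second factor have constituents in $\Sigma$. As in the proof of Lemma 1.3.2, every irreducible summand of $\mathcal N_n$ is an exterior product with first factor in $\Sigma$. Since $\mathrm{pr}_\sigma$ is self-adjoint, the second factors are dual to members of $\Sigma$.

By (6.1) and Lemma 6.1.3, any eigensheaf $\mathcal F$ is a constituent of $\mathcal N_n\star\mathcal F$. So it belongs to $\Sigma$. ∎

This proves Theorem 0.2.3(a). It also shows that the $f_i$ form a basis of $\mathcal A_m(\sigma)$ for $m$ large and divisible.

## 7. Calculating the norm

Write $\mathsf T$ for the image of $H^1_c(U,\check{\mathfrak g}_\sigma)$ in $H^1(U,\check{\mathfrak g}_\sigma)$. It is the part of weight $1$. In this section we prove Theorem 0.2.3(c) with $\mathsf T$ in place of $H^1$, and we show that $\dim\mathsf T=2\mathsf d$.

### 7.1. Deforming the eigenvalue

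**7.1.1.** For an eigensheaf $\mathcal F$, write $\mathsf H_W\mathcal F=\mathcal F\boxtimes\mathcal L_W$. Fusion makes $W\mapsto\mathcal L_W$ a monoidal functor. It respects the commutativity constraints up to scalars, which are trivial by (6.2). By the choice of $V$, the resulting $\check G_{\rm ad}$-local system is $\sigma$. So we may choose the eigen-isomorphisms compatibly with fusion.

For $\theta\in\operatorname{Ext}^l(\mathcal F_i,\mathcal F_j)$ and irreducible $W$, the Künneth formula gives
$$\mathsf H_W(\theta)=\theta\otimes1+\partial_W\theta,\qquad\partial_W\theta\in\operatorname{Ext}^{l-1}(\mathcal F_i,\mathcal F_j)\otimes H^1(U,\operatorname{End}W_\sigma).$$
The first term is $\theta$ itself, again by (6.2). By fusion, the $\partial_W$ form a tensor derivation. So they come from a Frobenius-equivariant map
$$\partial:\operatorname{Ext}^l(\mathcal F_i,\mathcal F_j)\to\operatorname{Ext}^{l-1}(\mathcal F_i,\mathcal F_j)\otimes H^1(U,\check{\mathfrak g}_\sigma).$$
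Its components are derivations for composition. They anticommute, because Hecke functors commute.

**Proposition 7.1.2.** *The map $\partial:\operatorname{Ext}^1(\mathcal F,\mathcal F)\to H^1(U,\check{\mathfrak g}_\sigma)$ is injective.*

*Proof.* Let $\widetilde{\mathcal F}$ be a self-extension in the kernel. Then $\mathsf H_V\widetilde{\mathcal F}\simeq\widetilde{\mathcal F}\boxtimes V_\sigma$. So $\mathrm{Av}^n\widetilde{\mathcal F}$ lies in perverse degrees $\le2n$, and its cohomology in degree $2n$ is $\widetilde{\mathcal F}$.

By Theorem 2.1.2(b), the cone of $\mathrm{Av}^n\widetilde{\mathcal F}\to\mathcal N_n\star\widetilde{\mathcal F}$ lies in degrees $\le2n-2$. Hence $\widetilde{\mathcal F}\simeq{}^pH^{2n}(\mathcal N_n\star\widetilde{\mathcal F})$. This is semisimple by Theorem 6.2.1. ∎

### 7.2. The determinant line bundle

**7.2.1.** Let $\eta\in H^2(Y)$ be the first Chern class of $\det R\Gamma(X,\mathfrak g_{\mathcal E})$. We ignore Tate twists in this subsection. Fix a non-trivial irreducible $W\in\operatorname{Rep}(\check G_{\rm ad})$ and a pure lisse $E$.

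For use in Sect. 8, we allow one leg to meet $S$. On the stack $\mathrm{Hk}$ with $n=1$, take a perverse subsheaf of the intermediate extension attached to $(W,E)$, agreeing with it over $U$. It defines a functor $\mathsf K:\mathcal D\to D(Y\times X)$, which commutes with $\mathsf H_W$.

The class $\eta$ acts on $\mathsf K\mathsf H_W\simeq\mathsf H_W\mathsf K$ in four ways. It acts through the initial bundle, the two intermediate bundles, and the final bundle. Let
$$\Theta=\eta_0-\eta_1-\eta_2+\eta_{12}$$
be the alternating sum.

**Lemma 7.2.2.** *We have $\Theta=[\mathrm{diag}]\cdot\Omega$. Here $[\mathrm{diag}]$ is the class, with supports, of the diagonal in $U\times X$, and $\Omega\in\operatorname{End}_{\check G}(W\otimes W)$ is non-zero.*

*Proof.* Away from the diagonal, factorization trivializes the alternating product of the four determinant bundles. So $\Theta$ lifts to a class supported on the diagonal. Near the diagonal the two-leg Satake sheaf is ULA. Such a class is therefore $[\mathrm{diag}]$ times an endomorphism $\Omega$ of the fusion product.

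Let $\lambda$ be the highest weight of $W$. Restrict to the modifications of a $T$-bundle by $\lambda y_1+\lambda y_2$. There the alternating product is $\mathcal O(\mathrm{diag})^{\pm N}$, with $N=\sum_\alpha\langle\alpha,\lambda\rangle^2$. Its class on $U\times U$ is non-zero since $g>0$. Hence $\Omega\ne0$. ∎

**7.2.3.** Let $\mathcal F$ be an eigensheaf, and put
$$\kappa=\partial(\eta\cdot\mathrm{id}_{\mathcal F})\in\operatorname{Ext}^1(\mathcal F,\mathcal F)\otimes H^1(U,\check{\mathfrak g}_\sigma).$$
By Poincaré duality, we regard it as a map $\kappa:H^1_c(U,\check{\mathfrak g}_\sigma)\to\operatorname{Ext}^1(\mathcal F,\mathcal F)$.

**Proposition 7.2.4.** *The composite $\partial\kappa$ is a non-zero multiple of the natural map $H^1_c\to H^1$. Consequently, $\partial$ identifies the weight $1$ part of $\operatorname{Ext}^1(\mathcal F,\mathcal F)$ with $\mathsf T$, and $\kappa$ factors through $\mathsf T$.*

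*Proof.* Take $E$ trivial and restrict to $U\times U$. On $\mathcal F$ we have $\Theta=\partial\partial\eta$. So $[\mathrm{diag}]\cdot\Omega$ lies in $H^1(U,\check{\mathfrak g}_\sigma)^{\otimes2}$.

For each irreducible $W'\subset\operatorname{End}W$, the diagonal class gives the copairing on $H^1(X,j_*W'_\sigma)$. This space is non-zero because $g\ge2$. Hence $\Omega$ lies in $\check{\mathfrak g}\otimes\check{\mathfrak g}$, and is a non-zero multiple of the Casimir element. This proves the first assertion. The others follow from Proposition 7.1.2. ∎

### 7.3. The Gram matrix

**7.3.1.** Enlarge $\mathbb F_q$ so that the $\mathcal F_i$ are defined over it, and so that the Frobenius eigenvalues below generate a torsion-free group $\Lambda$. We regard traces of Frobenius as elements of $\mathbb Z[\Lambda]$. This ring is factorial, and it is graded by integral weights. The *width* of a non-zero element is its highest weight minus its lowest weight.

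The Gram matrix $\Gamma=(\langle f_i,f_j\rangle)$ has as entries the classes of
$$R\Gamma_c(Y,\mathcal F_i\otimes\mathbb D\mathcal F_j)=R\!\operatorname{Hom}(\mathcal F_i,\mathcal F_j)^*.$$
The group $\operatorname{Ext}^l$ has weights $\ge l$, by [BBD]. So $\Gamma$ is the identity plus terms of negative weight. By Proposition 7.2.4, the weight $-1$ part of $\det\Gamma$ is $-r[\mathsf T^*]$.

By Theorem 6.2.1, formula (6.1) says, up to sign and transposition, that
$$Q^{\mathsf d/2}M^n\,\Gamma=\lambda_n\cdot\mathrm{Id}.\tag{7.1}$$

**7.3.2.** We first compute the width of $\det\Gamma$ by hard Lefschetz.

The extreme weights of $\lambda_n$ are $0$ and $2n$. By (7.1), the highest part of $M^n$ is a scalar matrix of weight $2n-\mathsf d$. By Theorem 2.1.2(a), its lowest part is then a scalar matrix of weight $\mathsf d$. Using (7.1) again, the lowest part of $\Gamma$ is a scalar matrix of weight $-2\mathsf d$. So $\det\Gamma$ has width $2r\mathsf d$.

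**7.3.3.** We now compute it by divisibility.

We have $\lambda_{n+1}-\lambda_n=Q^{n+1}\prod(1-\alpha_i^{-1})$. So $\det\Gamma$ divides $\prod(1-\alpha_i^{-1})^r$.

Each $\alpha_i$ has weight $1$, so it is primitive in $\Lambda$, and $1-\alpha_i^{-1}$ is irreducible. Hence $\det\Gamma$ is a product of such factors. Their number is the width of $\det\Gamma$. It is also the number of terms of weight $-1$, which is $r\dim\mathsf T$. We conclude that
$$\dim\mathsf T=2\mathsf d.\tag{7.2}$$

**7.3.4.** Choose a basis of $\mathsf T$. It gives anticommuting derivations $\partial_a$, and classes $\kappa_b\in\operatorname{Ext}^1(\mathcal F_j,\mathcal F_j)$ with $\partial_a\kappa_b=\delta_{ab}$.

Every element of $\operatorname{Ext}^\bullet(\mathcal F_i,\mathcal F_j)$ is then uniquely a sum of terms $\kappa_{b_1}\cdots\kappa_{b_l}\theta$, where $b_1<\dots<b_l$ and all the $\partial_a$ kill $\theta$. Thus every entry of $\Gamma$ is divisible by
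$$L=\det(1-\mathrm{Frob}^{-1},\mathsf T)=\det(1-Q^{-1}\mathrm{Frob},\mathsf T).$$

By (7.2), the extreme weights of $L$ are $-2\mathsf d$ and $0$. By Sect. 7.3.2, $\Gamma/L$ is therefore concentrated in weight $0$. Hence
$$\Gamma=L\cdot\mathrm{Id}.\tag{7.3}$$

## 8. Inertial invariants

It remains to show that $\check{\mathfrak g}$ has no inertial invariants, and to remove the assumption that $m$ is large.

### 8.1. Large residue fields

**Proposition 8.1.1.** *Theorem 0.2.5 holds for $\pi\in\Pi_m$ when $m\gg0$.*

**8.1.2. Step 0.** Take a curve of genus at least $2$, with $s$ large. By Proposition 3.2.2, there are dense parameters $\sigma$ and $\sigma'$, with component $\pi$ at all points of $S$, whose adjoint local systems are not geometrically isomorphic. We take $\mathbb F_Q$ as the new base field.

Fix a non-trivial irreducible $W\in\operatorname{Rep}(\check G_{\rm ad})$, and put $E=W_{\sigma'}^\vee$. By Goursat's lemma, $\mathcal L=W_\sigma\otimes E$ is geometrically irreducible. For $x\in S$ we have
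$$\mathcal L^{I_x}\simeq\operatorname{End}_{I_x}(W_\sigma).$$
Let $\mathcal F$ be a $\sigma$-eigensheaf, and let $\xi\in\check{\mathfrak g}_\sigma^{I_x}$. We will show that $\xi=0$.

**8.1.3. Step 1.** Apply Theorem 2.1.2 to $(W,E)$ with $n=1$. The complexes $b_x=b_{x,1}$ lie in degree $0$. Specialization gives a map
$$b_x\star\mathcal F\to\mathcal F\otimes\mathcal L^{I_x}.\tag{8.1}$$
We claim that it is an isomorphism. By Theorem 4.1.1, the two sides have the same trace functions. So it suffices to prove injectivity.

By the triangle $\mathrm{Av}\,\Delta\to\mathcal N_1\to\bigoplus b_x$, it is enough to show that ${}^pH^0(\mathcal N_1\star\mathcal F)\to b_x\star\mathcal F$ vanishes.

Define $\mathcal K\star_*\mathcal G=\mathbb D(\mathbb D\mathcal K\star\mathbb D\mathcal G)$. The kernel $\Delta$ is the unit for both convolutions. The usual exchange maps for $!$- and $*$-operations give a morphism
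$$\mathcal K\star\mathcal F=\mathcal K\star(\Delta\star_*\mathcal F)\to(\mathcal K\star\Delta)\star_*\mathcal F=\mathcal K\star_*\mathcal F.$$
It is natural in $\mathcal K$, and is an isomorphism for the translations $\delta_a$. So the map in question factors through ${}^pH^0(\mathcal N_1\star_*\mathcal F)$.

Since $H^2_c(U,\mathcal L^\vee)=0$, the above triangle for the dual data shows that $\mathbb D\mathcal N_1\star\mathbb D\mathcal F$ lies in degrees $\le-1$. Hence $\mathcal N_1\star_*\mathcal F$ lies in degrees $\ge1$. This proves the claim.

Thus $\mathcal L^{I_x}$ is the direct sum of at most $|A|$ subspaces, the images of the $b^a_{x,1}$.

**8.1.4. Step 2.** We claim that $\xi$ preserves every line $\mathsf l$ contained in one of these subspaces.

In Sect. 7.2.1, take the subsheaf whose restriction to $x$ is $\delta_a\otimes\mathsf l$, and which vanishes at the other points of $S$. Then $\mathsf K\mathcal F\simeq\mathcal F\boxtimes\mathcal M$, where $j_!\mathcal L\subset\mathcal M\subset j_*\mathcal L$ has stalk $\mathsf l$ at $x$. As in Sect. 7.1.1, the functor $\mathsf K$ induces a map
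$$\partial_{\mathcal M}:\operatorname{Ext}^1(\mathcal F,\mathcal F)\to\operatorname{Ext}^1(\mathcal M,\mathcal M).$$

On $\mathcal F$ we have $\Theta=\mathsf K(\kappa)-\kappa\boxtimes1$. By Lemma 7.2.2, $\partial_{\mathcal M}\circ\kappa$ is therefore a non-zero multiple of the natural map
$$H^1_c(U,\check{\mathfrak g}_\sigma)\to\operatorname{Ext}^1(\mathcal M,\mathcal M).$$

By Proposition 7.2.4, $\kappa$ kills the boundary class of $\xi$. The image of that class in $\operatorname{Ext}^1(\mathcal M,\mathcal M)$ is the deformation that keeps $\mathcal L$ constant and moves the stalk to $(1+\epsilon\xi)\mathsf l$. This deformation is thus trivial. Since $\mathcal L$ has only scalar endomorphisms, we obtain $\xi\mathsf l\subset\mathsf l$.

**8.1.5. Step 3.** By Steps 1 and 2, left multiplication by $\xi$ on $\operatorname{End}_{I_x}(W_\sigma)$ is diagonalizable, with at most $|A|$ eigenvalues. The same is then true of $\xi$ acting on $W$. Since $W$ is arbitrary, $\xi=0$.

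In particular, the monodromy operator of $\sigma$ at $x$ vanishes, and $\check{\mathfrak g}^{\varphi_\pi(I)}=0$. Let $\mathsf a$ be the Artin conductor of $\mathrm{Ad}\circ\varphi_\pi$. The Grothendieck–Ogg–Shafarevich formula and (7.2) give
$$(2g-2)\dim G+s\,\mathsf a=2\mathsf d=(2g-2)\dim G+2sc.$$
Hence $\mathsf a=2c$. ∎

**8.1.6. End of the proof of Theorem 0.2.3.** In the setting of that theorem, $\mathcal A_m(\sigma)\neq0$ for some large $m$. So $\check{\mathfrak g}_\sigma$ has no inertial invariants at $S$, and $\mathsf T=H^1(U,\check{\mathfrak g}_\sigma)$. Point (b) follows from Propositions 7.1.2 and 7.2.4, together with (7.2). Point (c) is (7.3). ∎

### 8.2. Proof of Theorem 0.2.5

**8.2.1.** Take $S=\{x\}$ on a curve $X/\mathbb F_q$ of large gonality. Consider the trivial bundle, with its level structure translated by the element $g_0$ of Lemma 1.1.2(c).

An automorphism over $U$ that lies in $\widetilde J$ at $x$ has a pole of bounded order. So it is constant, and then trivial. The corresponding delta function therefore generates the regular representation of $\mathcal H_1$. Hence any given $\pi\in\Pi_1$ occurs in $\mathcal A_1$, with some parameter $\tau$.

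**8.2.2.** Take $V=\check{\mathfrak g}$ and $E$ trivial. For $m\gg0$, Proposition 8.1.1 shows that every $L$-function in Sect. 2.1.1 is a polynomial of degree $2\mathsf d$. Its leading coefficient is $Q^{\mathsf d}$, since $H^1$ is symplectic. Thus
$$[\mathrm{Av}^{2\mathsf d}\Delta]=Q^{\mathsf d},\qquad[\mathrm{Av}^n\Delta]=0\quad\text{for }n>2\mathsf d.$$
An identity between traces of $\mathrm{Frob}^m$ that holds for all large $m$ also holds for $m=1$. So $L(U,\check{\mathfrak g}_\tau,t)$ is a polynomial of degree $2\mathsf d$, with leading coefficient $q^{\mathsf d}$.

**8.2.3.** The degree of this $L$-function is $-\chi_c(U,\check{\mathfrak g}_\tau)$. The weight of its leading coefficient is
$$-\chi_c(U,\check{\mathfrak g}_\tau)-\dim\check{\mathfrak g}^{\varphi_\pi(I)}.$$
For a pure sheaf of weight $0$, this formula follows from [De]: the cohomology of the middle extension is pure, and a unipotent block of size $i$ at $x$ contributes one class of weight $1-i$. In general, the corrections from the weights of the summands cancel, because $\check{\mathfrak g}_\tau$ is self-dual.

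The degree and the weight both equal $2\mathsf d$. Hence $\check{\mathfrak g}^{\varphi_\pi(I)}=0$. The Grothendieck–Ogg–Shafarevich formula now shows that the Artin conductor is $2c$. ∎
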